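\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{question}[theorem]{Question}
\newtheorem*{claim*}{Claim}

\newcommand{\CC}{\mathrm{CC}_\omega}
\newcommand{\ESR}{\mathrm{ESR}}
\newcommand{\Col}{\mathrm{Col}}
\newcommand{\Hull}{\mathrm{Hull}}
\newcommand{\otp}{\mathrm{otp}}
\newcommand{\lh}{\mathrm{lh}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Ss}{\mathbb{S}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Pow}{\mathcal{P}}
\newcommand{\chang}{\twoheadrightarrow}
\newcommand{\seq}[2]{\langle #1\mid #2\rangle}
\newcommand{\Set}[2]{\{#1\mid #2\}}

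\title{The Infinite Chang Conjecture below Vop\v{e}nka's Principle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The sequential principles of \emph{Exact Structural Reflection} of Bagaria and L\"ucke are modelled on long versions of \emph{Chang's Conjecture}, and for sequences of length $\omega$ they yield rank-into-rank embeddings. We show that the infinite Chang Conjecture
$(\ldots,\aleph_3,\aleph_2,\aleph_1)\chang(\ldots,\aleph_2,\aleph_1,\aleph_0)$
can be forced from far less, namely from an extendible cardinal below a supercompact cardinal. Relative to \emph{Vop\v{e}nka's Principle}, it is consistent with the GCH that its analogue holds at all regular cardinals simultaneously. In the resulting model, every instance of Chang's Conjecture on the $\aleph_n$'s, of finite or infinite length, is true unless it is refuted by counting.
\end{abstract}
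\maketitle

\section{Introduction}

Given sequences $\seq{\lambda_i}{i<\eta}$ and $\seq{\kappa_i}{i<\eta}$ of infinite cardinals with $\eta\leq\omega$, the instance
$$(\ldots,\lambda_1,\lambda_0)\chang(\ldots,\kappa_1,\kappa_0)$$
of \emph{Chang's Conjecture} says that every structure\footnote{All structures are structures for countable first-order languages. We work in ZFC.} with domain $\sup_{i<\eta}\lambda_i$ has an elementary substructure $X$ with $|X\cap\lambda_i|=\kappa_i$ for all $i<\eta$. This paper is about the instance that shifts infinitely many consecutive cardinals by one step.

\begin{definition}[Infinite Chang Conjecture]
For an infinite cardinal $\kappa$, let $\CC(\kappa)$ be the statement that every structure with domain $\kappa^{+\omega}$ has an elementary substructure $X$ with $\kappa\subseteq X$ and $|X\cap\kappa^{+(n+1)}|=\kappa^{+n}$ for all $n<\omega$.
\end{definition}

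Shifts of this kind led Bagaria and L\"ucke \cite[Section 9]{BL} to their sequential principles of \emph{Exact Structural Reflection} ($\ESR$). For $\Pi_1$-definable classes, the finite versions of these principles are interleaved with the $n$-huge cardinals, and the version of length $\omega$ lies between $I3$ and $I1$. Its strengthenings gave rise to the exacting cardinals of \cite{ABL,ABGL}.

The classical results on consecutive cardinals follow the same hierarchy. After Silver's proof of the consistency of $(\aleph_2,\aleph_1)\chang(\aleph_1,\aleph_0)$, Kunen's method \cite{Ku} gave $(\kappa^{++},\kappa^+)\chang(\kappa^+,\kappa)$ for a given regular $\kappa$ from a huge cardinal. Foreman \cite{F82} obtained $(\aleph_3,\aleph_2,\aleph_1)\chang(\aleph_2,\aleph_1,\aleph_0)$ from a $2$-huge cardinal. At the next instance,
$$(\aleph_4,\aleph_3,\aleph_2,\aleph_1)\chang(\aleph_3,\aleph_2,\aleph_1,\aleph_0),$$
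this method meets the problem of \emph{ghost coordinates} \cite[p.~1040]{F10}, and Eskew and Shioya \cite{ES} record its consistency as open. Eskew and Hayut \cite{EH} obtained long instances from subcompact cardinals, but for sequences that do not overlap.

We prove that the entire infinite shift is consistent, and that its consistency does not require any form of hugeness.

\begin{theorem}\label{thm:main}
Let $\rho<\mu<\sigma$ be cardinals such that $\rho$ is regular, $\mu$ is extendible and $\sigma$ is supercompact. Then there is a generic extension, with the same bounded subsets of $\rho$, in which $\rho$ is regular, $\sigma=\rho^{+\omega}$ and $\CC(\rho)$ holds.
\end{theorem}

The principle $\CC(\kappa)$ is the strongest Chang Conjecture on its interval of cardinals. Call $f:\omega\to\omega$ a \emph{pattern} if $f(0)=0$ and $f(n)\leq f(n+1)\leq f(n)+1$ for all $n$. Suppose that a structure on $\kappa^{+\omega}$ codes injections of all its elements $\xi$ into $|\xi|$. Then each of its substructures $X\supseteq\kappa$ satisfies $|X\cap\kappa^{+(n+1)}|\leq|X\cap\kappa^{+n}|^+$. Hence there is a pattern $f$ with $|X\cap\kappa^{+n}|=\kappa^{+f(n)}$ for all $n$, and we say that $X$ \emph{realizes} $f$.

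\begin{theorem}\label{thm:patterns}
For every infinite cardinal $\kappa$, the following are equivalent:
\begin{enumerate}
\item $\CC(\kappa)$ holds.
\item For every pattern $f$, every structure with domain $\kappa^{+\omega}$ has an elementary substructure $X\supseteq\kappa$ that realizes $f$.
\end{enumerate}
\end{theorem}

The forcing used for Theorem \ref{thm:main} can be iterated so as to cover all regular cardinals.

\begin{theorem}\label{thm:global}
If $\delta$ is a Mahlo cardinal and a limit of extendible cardinals, then there is a generic extension in which $\delta$ is inaccessible, the $\mathrm{GCH}$ holds below $\delta$, and $\CC(\kappa)$ holds for every regular $\kappa<\delta$.
\end{theorem}

Under Vop\v{e}nka's Principle, the extendible cardinals form a stationary class \cite{Mag}, and so some extendible cardinal is a limit of extendible cardinals. This gives:

\begin{corollary}
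If $\mathrm{ZFC}$ is consistent with Vop\v{e}nka's Principle, then it is consistent with the $\mathrm{GCH}$ together with $\CC(\kappa)$ for all regular cardinals $\kappa$.
\end{corollary}

By \cite[Theorem 1.5]{BL}, Vop\v{e}nka's Principle is equivalent to a scheme of two-cardinal $\ESR$ for classes closed under isomorphic copies. So this low level of the $\ESR$ hierarchy already yields the consistency of the Chang Conjectures that motivate its highest levels. The patterns $f(n)=\max(n-m,0)$ also show that $\CC(\omega)$ makes $\aleph_\omega$ a Rowbottom cardinal, and hence a J\'onsson cardinal. We claim no priority for that consequence: the preprint \cite{SJ} obtains singular J\'onsson cardinals from an extendible cardinal, and credits Mezabarba with the initial argument at $\aleph_\omega$.

Let us outline the proof of Theorem \ref{thm:main}. After a Prikry forcing, we force with a plain iteration of L\'evy collapses. As in \cite{Ha,EH}, the cardinals that survive are successors in the ground model. To keep a given submodel $X$ elementary by means of master conditions, one needs generic filters over its transitive collapse $N$, and one needs each of them one stage early. In Kunen's method, $N$ is a rank initial segment of $V$. The filters must then be added by extra factors, and these factors need master conditions of their own. We instead let $N$ be a \emph{thin} model, locally an ultrapower of small width. We show in Section \ref{sec:thin} that the required filters can then be computed from the collapses themselves, so that no extra factors are needed.

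This argument builds on Laver's term forcing and on the transfer of generic filters along embeddings of small width (see \cite{Cu} for both). The use of Prikry forcing to handle structures on a singular cardinal was suggested by the consistency proof for exacting cardinals in \cite{ABGL}.

\section{Cardinality patterns}

\begin{lemma}\label{lem:up}
If $\CC(\kappa)$ holds, then so does $\CC(\kappa^{+m})$ for every $m<\omega$.
\end{lemma}

\begin{proof}
Fix a structure on $\kappa^{+\omega}$ with Skolem functions. For each term $F(\vec x,\vec y)$ and each $n\geq m$, add the function
$$\vec x\ \longmapsto\ \sup\bigl(\kappa^{+(n+1)}\cap\Set{F(\vec x,\vec y)}{\vec y\text{ is a tuple from }\kappa^{+m}}\bigr),$$
whose values are less than $\kappa^{+(n+1)}$. Apply $\CC(\kappa)$ to the expanded structure to obtain $X$, and let $X'$ be the hull of $X\cup\kappa^{+m}$ in the original structure. For $n\geq m$, the sets $X\cap\kappa^{+(n+1)}\subseteq X'\cap\kappa^{+(n+1)}$ have the same supremum. Hence both have cardinality $\kappa^{+n}$.
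\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:patterns}]
Statement (1) is the case $f(n)=\max(n-1,0)$ of (2). Conversely, assume (1), and fix a pattern $f$ and a structure on $\kappa^{+\omega}$ with Skolem functions. We construct substructures $\kappa^{+\omega}=X_0\supseteq X_1\supseteq\ldots$ such that
$$X_{m+1}\cap\kappa^{+m}=X_m\cap\kappa^{+m}\quad\text{and}\quad|X_m\cap\kappa^{+(m+r)}|=\kappa^{+(f(m)+r)}\text{ for all }r<\omega.$$
If $f(m+1)=f(m)+1$, let $X_{m+1}=X_m$. Otherwise, pick a bijection from $X_m$ to $\kappa^{+\omega}$ that maps each $X_m\cap\kappa^{+(m+r)}$ onto $\kappa^{+(f(m)+r)}$. Copy the structure along it, apply $\CC(\kappa^{+f(m)})$ to the copy, and let $X_{m+1}$ be the preimage of the resulting substructure. Then $\bigcap_{m<\omega}X_m$ is an elementary substructure that contains $\kappa$ and realizes $f$.
\end{proof}

\section{Iterated collapses}

From now on, we fix a regular cardinal $\rho$. A partial order is \emph{$\nu$-closed} if descending sequences of length less than $\nu$ have lower bounds. We let $\Col(\nu,\gamma)$ be the set ${}^{<\nu}\gamma$, ordered by reverse inclusion, and we identify its generic filters with their unions. The ${<}\rho$-support product of the $\Col(\rho,\xi)$ for $0<\xi<\varepsilon$ is denoted by $\Col(\rho,{<}\varepsilon)$.

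\begin{fact}[see {\cite[Section 14]{Cu}}]\label{fact:col}
Let $\nu$ be regular and let $\gamma>\nu$ be inaccessible. Every separative $\nu$-closed partial order of cardinality $\gamma$ that forces $|\gamma|=\nu$ is forcing equivalent to $\Col(\nu,\gamma)$.
\end{fact}

Given a finite or infinite sequence $\beta_0<\beta_1<\ldots$ of inaccessible cardinals above $\rho$, we always write $\kappa_n=\beta_n^+$ and
$$\PP_0=\Col(\rho,{<}\beta_0),\qquad\PP_{n+1}=\PP_n*\dot{\Col}(\kappa_n,\beta_{n+1}).$$
In the second factor we use all suitable names in $V_{\beta_{n+1}}$. Thus $\PP_n$ is a subset of $V_{\beta_n}$ that is definable from $\rho,\beta_0,\ldots,\beta_n$. We call it a \emph{collapse iteration with top $\beta_n$}.

If the sequence is infinite, with supremum $\sigma$, then $\PP_\omega$ denotes the inverse limit, and $p|_n$ denotes the restriction of a condition $p$ to $\PP_n$. The forcing $\PP_\omega$ is $\rho$-closed, and its quotient by $\PP_n$ is $\kappa_n$-closed. Therefore, in its extensions, the cardinals between $\rho$ and $\sigma$ are $\beta_0,\kappa_0,\kappa_1,\ldots$. Moreover, $2^{\kappa_n}=\kappa_{n+1}$ holds there, because all new subsets of $\kappa_n$ are added by $\PP_{n+1}$, and the next iterand collapses their number to $\kappa_{n+1}$.

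The \emph{$n$-th truncation} of $F:{}^{<\omega}\sigma\to\sigma$ is obtained by restricting $F$ to ${}^{<\omega}\kappa_n$ and replacing all values outside $\kappa_n$ by $0$.

\begin{lemma}\label{lem:fusion}
If $p\in\PP_\omega$ forces $\dot F:{}^{<\omega}\sigma\to\sigma$, then there are $p'\leq p$ and $\PP_{n+1}$-names $\dot F_n\subseteq V_{\beta_{n+1}}$ such that, for all $n$, the condition $p'$ forces $\dot F_n$ to be the $n$-th truncation of $\dot F$.
\end{lemma}

\begin{proof}
Let $p_0=p$. The quotient by $\PP_{n+1}$ adds no $\kappa_n$-sequences. By the maximum principle, there is $p_{n+1}\leq p_n$ with $p_{n+1}|_{n+1}=p_n|_{n+1}$ that forces the $n$-th truncation to be the value of a nice $\PP_{n+1}$-name. Each coordinate of $\seq{p_n}{n<\omega}$ is eventually constant, and the eventual values form $p'$.
\end{proof}

Let $\RR$ be a collapse iteration with top $b$. A \emph{code} for $\RR$ is a $\Col(\rho,{<}b+1)$-name $\dot G\in H_{b^+}$ such that $\dot G$ is forced to be a $V$-generic filter on $\RR$, and every $r\in\RR$ is forced into $\dot G$ by some condition. The name for the $\Col(\rho,{<}\beta_0)$-part of the generic filter is a code for $\PP_0$, which we call the \emph{canonical} one.

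\begin{lemma}\label{lem:code}
For every code $\dot G$ for $\PP_n$, there is a code for $\PP_{n+1}$ whose restriction to $\PP_n$ is forced to be $\dot G$.
\end{lemma}

\begin{proof}
Work in an extension by $\Col(\rho,{<}\beta_n+1)$, and let $G$ be the value of $\dot G$. No sequences of ordinals of length less than $\rho$ were added, so $\QQ=\Col(\kappa_n,\beta_{n+1})^{V[G]}$ is $\rho$-closed. By Fact \ref{fact:col}, the unused factor $\Col(\rho,\beta_{n+1})$ is equivalent to $\QQ\times\Col(\rho,\beta_{n+1})$. It therefore adds a generic filter on $\QQ$, which can be forced to contain any given condition.
\end{proof}

\section{Generic filters over thin models}\label{sec:thin}

In this section, we fix inaccessible cardinals $\beta_0<\ldots<\beta_{n+1}<\theta$ above $\rho$ and write
$$\mu=\beta_0,\qquad\beta=\beta_n,\qquad\kappa=\kappa_n,\qquad\gamma=\beta_{n+1},\qquad\PP=\PP_n.$$
We also fix, in $V$, a transitive set $N$ and an elementary embedding $k:V_\theta\to N$ with critical point $\mu$. Let $\RR$ be a collapse iteration in the sense of $N$ whose top $b$ satisfies $\mu\leq b<k(\mu)$, and set $\nu=(b^+)^N$. Finally, let $H*h$ be $\PP_{n+1}$-generic over $V$, and let $G\in V[H*h]$ be $\RR$-generic over $N$.

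\begin{definition}
The embedding $k$ is \emph{$(\beta,\nu)$-narrow} if the following hold in $V$:
\begin{enumerate}
\item[(N1)] There are $I\in V_\theta$ with $|I|\leq\beta$ and $s\in k(I)$ such that every element of $N$ belongs to a set of $N$-cardinality less than $\nu$ of the form $k(f)(s)$, where $f\in V_\theta$ is a function on $I$.
\item[(N2)] There is a set $Z$ with $k[\kappa]\subseteq Z\subseteq k(\kappa)$ such that, for all $\zeta<k(\kappa)$, the set $Z\cap\zeta$ belongs to $N$ and has $N$-cardinality less than $\nu$.
\end{enumerate}
\end{definition}

Since $\nu<k(\mu)$, we may assume in (N1) that all values of $f$ have cardinality less than $\mu$. Taking their union, we see that
\begin{equation}\label{eq:cover}
\text{every $x\in k(Y)$ belongs to $k(Y_0)$ for some $Y_0\subseteq Y$ with $|Y_0|\leq\beta$.}
\end{equation}
In particular, (N1) implies that $k[\kappa]$ is cofinal in $k(\kappa)$.

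The embedding $k$ does not lift to $V[H]$ inside $V[H*h]$, since $\mu$ is a successor cardinal there. The following notion is our substitute for a lift. We write $\dot H$ for the canonical name of the generic filter on $\PP$, or on an image of $\PP$. Since $b<k(\mu)$, codes for $\RR$ in $N$ can be viewed as $k(\PP)$-names.

\begin{definition}
A pair $(m,\dot G)\in N$ \emph{ties $H$ to $G$ along $k$} if $m$ is a condition in $k(\PP)$ with trivial first coordinate, $\dot G$ is a code for $\RR$ in $N$, and for every $p\in H$ there is $r\in G$ such that, in $N$,
$$m\Vdash_{k(\PP)}\text{``if $r\in\dot G$, then $k(p)\in\dot H$''}.$$
\end{definition}

Given such a pair, call a statement $\varphi$ of the forcing language of $k(\PP)$ \emph{valid} if there is $r\in G$ such that $m$ forces ``if $r\in\dot G$, then $\varphi$''. For the instances of a fixed formula, validity is definable in $N[G]$. No contradiction is valid, because $m$ has trivial first coordinate and $\dot G$ is a code.

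Moreover, if $\seq{\varphi_x}{x\in Y}\in N$ is a family of valid instances of one formula, then its conjunction is valid. To see this, let $B_x$ be the set of $r\in\RR$ such that $m$ forces ``if $r\in\dot G$, then $\varphi_x$''. Some $r\in G$ forces over $N$ that the generic filter meets every $B_x$. Since $\dot G$ is forced to be $N$-generic, this $r$ witnesses the validity of the conjunction.

Let $\Sigma$ be the set of $\PP$-names in $V_\gamma$ for ordinals below $\gamma$, and let $T$ be the tree ${}^{<\kappa}\Sigma$ of $V$, viewed as a $\kappa$-closed forcing. For $\tau\in T$, set $\tau^H=\seq{\tau(\xi)^H}{\xi<\lh(\tau)}$. Every extension of $\tau^H$ in $\Col(\kappa,\gamma)^{V[H]}$ is the value of an extension of $\tau$. Hence
\begin{equation}\label{eq:dense}
\text{every dense subset of $T$ in $V$ has an element $\tau$ with $\tau^H\subseteq h$.}
\end{equation}

The next lemma is the main step of the paper.

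\begin{lemma}\label{lem:generic}
Assume that $k$ is $(\beta,\nu)$-narrow and that $(m,\dot G)$ ties $H$ to $G$ along $k$. Then every condition in $\Col(\nu,k(\gamma))^{N[G]}$ extends to an $N[G]$-generic $g\in V[H*h]$ for which there is a set $\F\subseteq k(T)$ in $N[G*g]$ with the following properties:
\begin{enumerate}
\item If $\tau\in T$ and $\tau^H\subseteq h$, then $k(\tau)\in\F$.
\item If $\tau_0,\tau_1\in\F$, then it is valid that $\tau_0^{\dot H}$ and $\tau_1^{\dot H}$ are comparable.
\end{enumerate}
\end{lemma}

\begin{proof}
Set $M=N[G]$. As $\RR$ is small, $\nu$ and $k(\kappa)$ are regular in $M$, and $k(\beta)$ and $k(\gamma)$ are inaccessible in $M$.

In $M$, call $\dot x,\dot y\in k(\Sigma)$ equivalent if $\dot x=\dot y$ is valid, and write $[\dot x]$ for the class of $\dot x$. Distinct check names are inequivalent, so there are $k(\gamma)$ many classes. Let $\KK$ be the tree of all sequences of classes of length less than $k(\kappa)$ in $M$. For $\tau\in k(T)$, let $[\tau]=\seq{[\tau(\zeta)]}{\zeta<\lh(\tau)}\in\KK$.

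\begin{claim*}
Every $u\in\KK$ is of the form $[\tau]$ with $\tau\in k(T)$.
\end{claim*}

\begin{proof}[Proof of the Claim]
Pick a sequence $v\in M$ of representatives for $u$ and an $\RR$-name $\dot v\in N$ for $v$. In $N$, choose for each $\zeta<\lh(u)$ a name $\tau(\zeta)\in k(\Sigma)$ for the result of the following procedure: evaluate $\dot v$ by $\dot G$, take the $\zeta$-th entry, and evaluate this entry by $\dot H$. If this does not give an ordinal below $k(\gamma)$, the result is $0$. For each $\zeta$, some $r\in G$ forces that the $\zeta$-th entry of $\dot v$ is $v(\zeta)$. This $r$ witnesses that $\tau(\zeta)=v(\zeta)$ is valid.
\end{proof}

If $\tau_0,\tau_1\in T$ and $\tau_0^H\subseteq\tau_1^H$, then some $p\in H$ forces this inclusion. Since $k(p)\in\dot H$ is valid, we get $[k(\tau_0)]\subseteq[k(\tau_1)]$. Therefore
$$K=\bigcup\Set{[k(\tau)]}{\tau\in T,\ \tau^H\subseteq h}$$
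is a function on $k(\kappa)$ whose proper initial segments belong to $\KK$.

For $\zeta\leq k(\kappa)$, let $\C_\zeta=\Col(\nu,\zeta)^M$, and let $\C=\C_{k(\kappa)}$. We shall construct $c$ such that $(c,K)$ is generic for $\C\times\KK$ over $M$, by reading the entries of $K$ as instructions to meet dense sets.

Fix $I$, $s$ and $Z$ witnessing narrowness, and a well-ordering of $\C$ in $M$. In $V$, list all functions from $I$ to $V_\gamma$ as $\seq{f_x}{x<\gamma}$, and let $\seq{\hat f_y}{y<k(\gamma)}$ be the image of this list under $k$. We define a continuous increasing sequence of conditions $c_\zeta\in\C_\zeta$ for $\zeta<k(\kappa)$, starting with $c_0=\emptyset$. Suppose that
\begin{itemize}
\item $\zeta\in Z$,
\item $K(\zeta)=[\check y]$ for some $y<k(\gamma)$, and
\item $\hat f_y(s)$ has $N$-cardinality less than $\nu$.
\end{itemize}
Then $c_{\zeta+1}$ is the least extension of $c_\zeta$ in $\C_\zeta$ that lies in all dense open subsets of $\C_\zeta$ of the form $\dot O^G$ with $\dot O\in\hat f_y(s)$. It exists because $\C_\zeta$ is $\nu$-closed in $M$. In all other cases, $c_{\zeta+1}=c_\zeta$.

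For $\zeta<k(\kappa)$, the recursion up to $\zeta$ can be carried out in $M$ from $K\restriction\zeta$ and $Z\cap\zeta$, and it has fewer than $\nu$ non-trivial steps there. So $c_\zeta\in\C_\zeta$ also holds at limits. Let $c=\bigcup_{\zeta<k(\kappa)}c_\zeta$.

\begin{claim*}
The pair $(c,K)$ is $(\C\times\KK)$-generic over $M$.
\end{claim*}

\begin{proof}[Proof of the Claim]
Let $D\in M$ be a dense open subset of $\C\times\KK$. By the first claim, the set $\Set{(d,\tau)}{(d,[\tau])\in D}$ is dense open in $\C\times k(T)$. Let $\dot D\in N$ be an $\RR$-name for it that is forced to be dense open by the trivial condition.

Work in $N$. For $\zeta<k(\kappa)$, let $D_\zeta$ be the set of all $\tau\in k(T)$ such that
$$\Vdash_\RR\text{``every $d\in\dot\C_\zeta$ has an extension $d'\in\dot\C_{\lh(\tau)}$ with $(d',\tau)\in\dot D$''}.$$
This set is open. To see that it is dense, fix at most $k(\beta)$ names for elements of $\dot\C_\zeta$ that are forced to exhaust $\dot\C_\zeta$. This is possible because $|\zeta|\leq k(\beta)$ and $k(\beta)$ is an inaccessible cardinal above $\nu$. Given one of these names $\dot d$, a condition $r\in\RR$ and $\tau\in k(T)$, there are $r'\leq r$ and $\tau'\supseteq\tau$ such that $r'$ forces $\dot d$ to have an extension $d'$ with $(d',\tau')\in\dot D$. By strengthening $r'$ and lengthening $\tau'$, we can ensure that $d'$ is forced to lie in $\dot\C_{\lh(\tau')}$. Since $k(T)$ is $k(\kappa)$-closed, we can treat all pairs $(r,\dot d)$ in turn and arrive at an element of $D_\zeta$.

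Now work in $V$. By \eqref{eq:cover}, there is a set $Y_0$ of at most $\beta$ many $\kappa$-sequences of dense open subsets of $T$ with $\seq{D_\zeta}{\zeta<k(\kappa)}\in k(Y_0)$. Let $\vec E=\seq{E_\xi}{\xi<\kappa}$ be their pointwise intersection. Then every $E_\xi$ is dense open, and $k(\vec E)_\zeta\subseteq D_\zeta$ for all $\zeta<k(\kappa)$.

Given $\tau_0\in T$, build a continuous, strictly increasing sequence $\seq{\tau_\iota}{\iota\leq\beta}$ in $T$ with $\tau_{\iota+1}\in E_{\lh(\tau_\iota)}$. Set $\tau=\tau_\beta$ and $\eta=\lh(\tau)$. Then $k(\tau)$ is the union of an increasing sequence $\seq{\hat\tau_\iota}{\iota<k(\beta)}\in N$ with $\hat\tau_{\iota+1}\in D_{\lh(\hat\tau_\iota)}$. Since $k(\beta)$ remains regular and is greater than $\nu$, it is forced that each element of $\dot\C_{k(\eta)}$ lies in some $\dot\C_{\lh(\hat\tau_\iota)}$. Hence
$$\Set{d\in\dot\C_{k(\eta)}}{(d,k(\tau))\in\dot D}$$
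is forced to be dense open in $\dot\C_{k(\eta)}$. Let $\dot O\in k(V_\gamma)$ be a name for this set. By (N1), there is $x<\gamma$ such that $k(f_x)(s)$ contains $\dot O$ and has $N$-cardinality less than $\nu$.

The sequences $\tau^\frown\langle\check x\rangle$ obtained in this way form a dense subset of $T$. This set lies in $V$, as it is defined from $\dot D$ without reference to $G$. By \eqref{eq:dense}, we may assume that $\tau^H=h\restriction\eta$ and $h(\eta)=x$. Then
$$k(\eta)\in Z,\qquad K\restriction k(\eta)=[k(\tau)],\qquad K(k(\eta))=[k(\check x)],\qquad\hat f_{k(x)}=k(f_x).$$
So the recursion puts $c_{k(\eta)+1}$ into $\dot O^G$, and this means that $(c_{k(\eta)+1},K\restriction k(\eta))\in D$.
\end{proof}

In $M$, the partial order $\C\times\KK$ is separative and $\nu$-closed, has cardinality $k(\gamma)$, and collapses $k(\gamma)$ to $\nu$. By Fact \ref{fact:col}, we have $M[c,K]=M[g]$ for some $g$ that is $\Col(\nu,k(\gamma))^M$-generic over $M$. Replacing an initial segment of $g$ by a given condition of the same length affects neither the genericity of $g$ nor the model $M[g]$.

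Finally, let $\F=\Set{\tau\in k(T)}{[\tau]\subseteq K}$. Then (1) follows from the definition of $K$, and (2) follows from the closure of validity under conjunctions.
\end{proof}

One further ultrapower restores the hypothesis of this lemma at the next level.

\begin{lemma}\label{lem:step}
Let $g$ be given by Lemma \ref{lem:generic}. Assume that $\nu<\delta<k(\mu)$ and that $\ell:N\to N'$, with $N'$ transitive, is the ultrapower of $N$ by a normal fine measure on $\Pow_\delta(k(\gamma))$ in $N$. Then some pair in $N'$ ties $H*h$ to $G*g$ along $k'=\ell\circ k$.
\end{lemma}

\begin{proof}
The model $N'$ is closed under $k(\gamma)$-sequences in $N$, and $k(\gamma)<\ell(\delta)<k'(\mu)$. The map $\ell$ fixes $\dot G$, $\RR$ and all elements of $\RR$. The models $N$ and $N'$ compute the same collapse iteration $\RR'=\RR*\dot\Col(\nu,k(\gamma))$, and they have the same generic filters on it. Apply Lemma \ref{lem:code} in $N'$ to extend $\dot G$ to a code $\dot G'$ for $\RR'$.

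For $\tau_0,\tau_1\in k(T)$, let $B(\tau_0,\tau_1)$ be the set of $r\in\RR$ such that $m$ forces ``if $r\in\dot G$, then $\tau_0^{\dot H}$ and $\tau_1^{\dot H}$ are comparable''. Let $\dot\F$ be a nice $\RR'$-name for $\F$. Pick $r'\in G*g$ forcing that the generic filter on $\RR$ meets $B(\tau_0,\tau_1)$ for all $\tau_0,\tau_1\in\dot\F$. The objects $B$, $\dot\F$ and $\ell\restriction k(T)$ belong to $N'$. So $N'$ contains a $k'(\PP)$-name $\dot t$ for a condition in $\Col(k'(\kappa),k'(\gamma))$ that is forced to equal
\begin{equation}\label{eq:union}
\bigcup\Set{\ell(\tau)^{\dot H}}{\tau\in\dot\F^{\dot G'}}
\end{equation}
whenever this union is a condition. Set $m'=(\ell(m),\dot t)$.

By the elementarity of $\ell$, if $r\in B(\tau_0,\tau_1)$, then $\ell(m)$ forces ``if $r\in\dot G$, then $\ell(\tau_0)^{\dot H}$ and $\ell(\tau_1)^{\dot H}$ are comparable''. Thus $\ell(m)$ forces that, if $r'\in\dot G'$, then \eqref{eq:union} is the union of a chain of at most $k(\gamma)<k'(\kappa)$ conditions, and is therefore equal to $\dot t$.

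Now let $(p,\dot u)\in H*h$. Strengthening $p$ inside $H$, we may assume that $p$ forces $\dot u=\tau^{\dot H}$ for some $\tau\in T$. Then $k(\tau)\in\F$. Pick $r''\leq r'$ in $G*g$ such that $r''$ forces $k(\tau)\in\dot\F$ and the $\RR$-part of $r''$ witnesses that $k(p)\in\dot H$ is valid. Then $\ell(m)$ forces that, if $r''\in\dot G'$, then $k'(p)\in\dot H$ and $k'(\dot u)=k'(\tau)^{\dot H}\subseteq\dot t$. Hence $(m',\dot G')$ ties $H*h$ to $G*g$ along $k'$.
\end{proof}

\section{Thin elementary submodels}\label{sec:models}

Assume now that $\mu>\rho$ is extendible and $\sigma>\mu$ is supercompact. We shall build elementary submodels whose transitive collapses satisfy the hypotheses of the previous section.

Since $\mu$ is extendible, there is a proper class of inaccessible cardinals. Fix an inaccessible $\theta>\sigma$ and an elementary embedding $e:V_\theta\to V_{\theta'}$ with critical point $\mu$ and $e(\mu)>\theta$. If every element of a set $Y$ belongs to some set in the range of $e$, then
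$$\Hull(Y)=\Set{e(f)(a)}{f\in V_\theta\text{ is a function},\ a\in{}^{<\omega}Y\cap\mathrm{dom}(e(f))}$$
is an elementary submodel of $V_{\theta'}$ that includes $Y$ and the range of $e$.

Let $\beta_0=\mu$, and let $\beta_1$ be the least inaccessible cardinal above $\mu$. A \emph{stem} is a finite increasing sequence of inaccessible cardinals below $\sigma$ that begins with $\beta_0,\beta_1$. For each inaccessible $\beta\in[\beta_1,\sigma)$, use elementarity to pick a normal fine measure $U_\beta\in\Hull(\{\sigma\})$ on $\Pow_\sigma(e(\beta))$. Let $W_\beta$ be its image under the map $y\mapsto\otp(y)$. Then $W_\beta$ is a non-principal $\sigma$-complete ultrafilter on $\sigma$. Since $e(\beta)$ is inaccessible, it concentrates on inaccessible cardinals.

Let $\Ss$ be the associated tree Prikry forcing. Its conditions are the trees of stems with a trunk, in which every node $t$ extending the trunk has a $W_{\max(t)}$-large set of immediate successors. They are ordered by inclusion, and an extension is \emph{direct} if it keeps the trunk. Conditions with the same trunk are compatible, the direct extension order is $\sigma$-closed, and every statement is decided by a direct extension of any given condition (see \cite[Section 1.2]{Gi}). Hence $\Ss$ adds a cofinal sequence $\seq{\beta_n}{n<\omega}$ in $\sigma$ and does not change $V_\sigma$.

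\begin{definition}
Given $z\in V_\theta$, a \emph{$z$-chain} along a stem $\langle\beta_0,\ldots,\beta_{l+1}\rangle$ is a sequence of models
$$X_n=\Hull(V_{\beta_1}\cup\{z,\sigma,\beta_1,y_1,\ldots,y_n\})\qquad(n\leq l),$$
where $y_n\in\bigcap(U_{\beta_n}\cap X_{n-1})$ and $\otp(y_n)=\beta_{n+1}$ for $0<n\leq l$.
\end{definition}

Given such a chain, set
$$s_n=\langle z,\sigma,\beta_1,y_1,\ldots,y_n\rangle,\qquad I_n=V_\mu^3\times\Pow_\mu(\beta_1)\times\ldots\times\Pow_\mu(\beta_n).$$
Then $|I_n|=\beta_n$, and $s_n\in e(I_n)$ because $e(\mu)>\theta$. Every element of $X_n$ has the form $e(f)(a,s_n)$, with $a\in V_{\beta_1}$ and $f$ a function on $V_\mu\times I_n$. It follows that
\begin{equation}\label{eq:size}
|X_n\cap e(Y)|\leq|Y|^{\beta_n}\cdot\beta_1\quad\text{for all }Y\in V_\theta.
\end{equation}

\begin{lemma}\label{lem:tree}
For every $z\in V_\theta$, there is a condition $S\in\Ss$ with trunk $\langle\beta_0,\beta_1\rangle$ and an assignment of a $z$-chain along $t$ to each node $t\in S$, such that extensions of nodes receive extensions of chains.
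\end{lemma}

\begin{proof}
Assign $\langle X_0\rangle$ to the trunk. Suppose that a chain with last model $X_l$ has been assigned to a node $t$ with maximum $\beta$. Since $U_\beta\subseteq e(V_{\beta+2})$, \eqref{eq:size} gives $|U_\beta\cap X_l|<\sigma$. Hence $A=\bigcap(U_\beta\cap X_l)\in U_\beta$. Let the successors of $t$ be the inaccessible cardinals above $\beta$ that are order types of elements of $A$. For each of them, extend the chain by one such element.
\end{proof}

Given a $z$-chain, let $i_n:N_n\to X_n$ be the inverse of the transitive collapse, and let $k_n=i_n^{-1}\circ e$. Then $k_n:V_\theta\to N_n$ has critical point $\mu$. Since $\rho,\beta_0,\ldots,\beta_{n+1},\sigma\in X_n$, we can define
$$\RR_n=i_n^{-1}(\PP_{n+1}),\qquad\nu_n=i_n^{-1}(\kappa_{n+1})=\otp(X_n\cap\kappa_{n+1}),\qquad\delta_n=i_n^{-1}(\sigma).$$
In $N_n$, the partial order $\RR_n$ is a collapse iteration, $\nu_n$ is the successor of its top, and $\beta_1<\nu_n<\delta_n<k_n(\mu)$.

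\begin{lemma}\label{lem:chain}
The following statements hold whenever the models involved are defined:
\begin{enumerate}
\item The map $\ell_n=i_{n+1}^{-1}\circ i_n$ is the ultrapower embedding of $N_n$ by a normal fine measure on $\Pow_{\delta_n}(k_n(\beta_{n+1}))$ in $N_n$, and $k_{n+1}=\ell_n\circ k_n$.
\item The maps $i_n$ and $i_{n+1}$ agree on $V_{\delta_n}^{N_n}$, and $X_{n+1}\cap V_\xi=X_n\cap V_\xi$ for all $\xi\in X_n\cap\sigma$.
\item $\RR_0=\PP_1$ and $\RR_{n+1}=\RR_n*\dot\Col(\nu_n,k_n(\beta_{n+1}))$, computed in either $N_n$ or $N_{n+1}$.
\item $\nu_0=X_0\cap\kappa_1<\kappa_1$, and $\nu_{n+1}=k_n(\kappa_{n+1})=\kappa_{n+1}$.
\item The embedding $k_n$ is $(\beta_n,\nu_n)$-narrow.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\bar U=i_n^{-1}(U_{\beta_{n+1}})$. The elements of $X_{n+1}$ are the values at $y_{n+1}$ of functions in $X_n$. By the choice of $y_{n+1}$, the map $[f]_{\bar U}\mapsto i_n(f)(y_{n+1})$ is an isomorphism from the ultrapower of $N_n$ by $\bar U$ onto $X_{n+1}$. This gives (1). Since $\ell_n$ has critical point $\delta_n$, (2) follows.

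By normality, $i_{n+1}$ sends $\ell_n[k_n(\beta_{n+1})]$ to $y_{n+1}$. Comparing order types, we obtain
$$i_{n+1}(k_n(\beta_{n+1}))=\beta_{n+2}.$$
Together with (2) and the closure of $N_{n+1}$ under $k_n(\beta_{n+1})$-sequences in $N_n$, this yields the formula for $\RR_{n+1}$ and the equality $\nu_{n+1}=k_n(\kappa_{n+1})$. We have $\RR_0=\PP_1$ because $V_{\beta_1}\cup\{\beta_1\}\subseteq X_0$.

For the same reason, $X_0\cap\kappa_1$ is an ordinal, and it is less than $\kappa_1$ because $|X_0\cap e(\mu)|\leq\beta_1$ by \eqref{eq:size}. Next, $k_n(\kappa_{n+1})$ is the order type of $X_n\cap e(\kappa_{n+1})$. Functions from $V_\mu\times I_n$ to $\kappa_{n+1}$ are bounded, so $e[\kappa_{n+1}]$ is cofinal in this set. By \eqref{eq:size}, its proper initial segments have cardinality at most $\beta_{n+1}$. This proves (4).

It remains to prove (5). The element $e(f)(a,s_n)$ of $X_n$ belongs to $\Set{e(f)(a',s_n)}{a'\in V_{\beta_1}}$. This set has cardinality at most $\beta_1$, and it has the form $e(f')(s_n)$ because $\beta_1$ is an entry of $s_n$. Hence $I_n$ and $i_n^{-1}(s_n)$ witness (N1). In particular, $k_n[\kappa_n]$ is cofinal in $k_n(\kappa_n)$.

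For $k_0$, the set $Z=k_0[\mu^+]$ witnesses (N2). Indeed, if $f:\mu\to\eta$ is onto, then $k_0[\eta]=k_0(f)[\mu]$ is an element of $N_0$ of cardinality at most $\mu<\nu_0$. For $k_{n+1}$, take $Z=\ell_n[\nu_{n+1}]$. By (4), we have $k_{n+1}[\kappa_{n+1}]\subseteq Z\subseteq k_{n+1}(\kappa_{n+1})$. The proper initial segments of $Z$ have order type less than $\nu_{n+1}$, and they belong to $N_{n+1}$ by its closure in $N_n$.
\end{proof}

\section{Master conditions}

We keep the notation of Section \ref{sec:models}. Fix $z\in V_\theta$, and let $\vec\beta=\seq{\beta_n}{n<\omega}$ be $\Ss$-generic below the condition given by Lemma \ref{lem:tree}. In $V[\vec\beta]$, we obtain the iteration $\PP_\omega$ and a sequence $\seq{X_n}{n<\omega}$ whose finite initial segments are $z$-chains in $V$. Set $X=\bigcup_{n<\omega}X_n$. By Lemma \ref{lem:chain}(2),
\begin{equation}\label{eq:stable}
X\cap V_{\kappa_{n+1}}=X_n\cap V_{\kappa_{n+1}}\quad\text{for all }n<\omega.
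\end{equation}
Note that $V$ and $V[\vec\beta]$ have the same partial orders $\PP_n$, with the same generic filters.

\begin{lemma}\label{lem:master}
In $V[\vec\beta]$, let $p\in\PP_\omega$ be such that $p|_n\in X$ for all $n$. Then there is $q\leq p$ such that, for every $n$ and every generic $H_{n+1}\subseteq\PP_{n+1}$ containing $q|_{n+1}$, the preimage $G_n=i_n^{-1}[H_{n+1}]$ is $\RR_n$-generic over $N_n$.
\end{lemma}

\begin{proof}
We define $q|_{n+1}\leq p|_{n+1}$ by recursion. Writing $H_n$ for the restriction of $H_{n+1}$ to $\PP_n$, we ensure in addition that some pair in $N_n$ ties $H_n$ to $G_n$ along $k_n$.

Let $q|_1=p|_1$. Since $i_0$ is the identity on $\PP_1$, we have $G_0=H_1$. In $N_0$, extend the canonical code for $\PP_0$ to a code $\dot G$ for $\PP_1$. Since $k_0$ is the identity on $\PP_0$, the trivial condition and $\dot G$ tie $H_0$ to $G_0$.

Now suppose that $q|_{n+1}$ has been defined, and work in $V[H_{n+1}]$ for a generic filter containing it. By \eqref{eq:stable}, there is $(r,\dot u)\in\RR_{n+1}$ with $i_{n+1}(r,\dot u)=p|_{n+2}$. Then $r\in G_n$. By Lemma \ref{lem:chain}, we can apply Lemma \ref{lem:generic} to $k_n$, $\RR_n$, $H_{n+1}$ and $G_n$. This yields an $N_n[G_n]$-generic function
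$$g:\nu_n\to k_n(\beta_{n+1})$$
in $V[H_{n+1}]$ that extends $\dot u^{G_n}$. The filter $G_n*g$ is $\RR_{n+1}$-generic over $N_{n+1}$. By Lemma \ref{lem:step}, some pair ties $H_{n+1}$ to $G_n*g$ along $k_{n+1}$.

Since $i_{n+1}[G_n]=i_n[G_n]\subseteq H_{n+1}$, the map $i_{n+1}$ lifts to an elementary embedding
$$i:N_{n+1}[G_n]\to V_{\theta'}[H_{n+1}].$$
The conditions $i(g\restriction\xi)$ for $\xi<\nu_n$ form a chain in $\Col(\kappa_{n+1},\beta_{n+2})^{V[H_{n+1}]}$. As $\nu_n<\kappa_{n+1}$, their union $t$ is a condition. It extends the value of the last coordinate of $p|_{n+2}$.

By the maximum principle, there is a $\PP_{n+1}$-name $\dot t$ for a condition such that $q|_{n+1}$ forces $\dot t$ to arise in this way. Let $q|_{n+2}=(q|_{n+1},\dot t)$. If $H_{n+2}$ is generic and contains this condition, then $i_{n+1}[G_n*g]\subseteq H_{n+2}$ for the corresponding $g$. So $G_{n+1}=G_n*g$, and the recursion continues.
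\end{proof}

\section{Proofs of the main theorems}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Consider the following statement about an extension of $V$ by $\Ss*\dot\PP_\omega$:
\begin{enumerate}
\item[$(*)$] For every $F:{}^{<\omega}\sigma\to\sigma$, there is $Y\subseteq\sigma$ closed under $F$ such that $\beta_1\subseteq Y\cap\kappa_1\in\kappa_1$ and $\otp(Y\cap\kappa_{n+1})=\kappa_n$ for all $n>0$.
\end{enumerate}

\begin{claim*}
Some condition $S_*\in\Ss$ forces that $\PP_\omega$ forces $(*)$.
\end{claim*}

\begin{proof}[Proof of the Claim]
Otherwise, every $\Ss$-extension contains $p\in\PP_\omega$ and a name $\dot F$ such that $p$ forces $\dot F$ to be a counterexample to $(*)$. By Lemma \ref{lem:fusion}, we may assume that there are $\PP_{n+1}$-names $\dot F_n\subseteq V_{\beta_{n+1}}$ that $p$ forces to be the truncations of $\dot F$. Fix an $\Ss$-name $\dot x$ for such a sequence $\seq{(p|_{n+1},\dot F_n)}{n<\omega}$. Its entries are forced to lie in $V_\sigma$.

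Define a partial function $z$ by letting $z(n,t)=w$ if some condition with trunk $t$ forces $\dot x(n)=\check w$. This is well defined because conditions with the same trunk are compatible, and $z\in V_\theta$. Let $\vec\beta$ be generic below the condition that Lemma \ref{lem:tree} gives for $z$. Let $X$ be the union of the resulting chain, and let $p$, $\dot F$ and the $\dot F_n$ correspond to the value of $\dot x$.

Each pair $(p|_{n+1},\dot F_n)$ equals $z(n,t)$ for some initial segment $t$ of $\vec\beta$. As $z,t\in X$, this pair belongs to $X$, and hence to $X_n$ by \eqref{eq:stable}. Take $q\leq p$ as in Lemma \ref{lem:master}, and let $H$ be $\PP_\omega$-generic over $V[\vec\beta]$ with $q\in H$. For each $n$, the map $i_n$ lifts to an elementary embedding of $N_n[G_n]$ into $V_{\theta'}[H_{n+1}]$. Its range contains the $n$-th truncation of $\dot F^H$ and has the same ordinals as $X_n$. So $X\cap\kappa_n$ is closed under this truncation.

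It follows that $Y=X\cap\sigma$ is closed under $\dot F^H$. By \eqref{eq:stable} and Lemma \ref{lem:chain}(4), $Y$ has the remaining properties listed in $(*)$. This contradicts the choice of $p$.
\end{proof}

Force below $S_*$ and then with $\PP_\omega$, obtaining a model $W$ of $(*)$. Finally, force over $W$ with $\Col(\rho,\kappa_0)$. This partial order has cardinality $\kappa_0$ in $W$. In the final model, we therefore have $\kappa_n=\rho^{+n}$ for all $n>0$, and $\sigma=\rho^{+\omega}$.

Given a structure on $\sigma$ in the final model, fix names in $W$ for its Skolem functions. For each of these names and each condition, consider the function that sends a tuple to the value decided by the condition, or to $0$ if there is none. There are $\kappa_0$ many such functions in $W$. Code them into one function $F:{}^{<\omega}\sigma\to\sigma$, using ordinals below $\kappa_0$ as first arguments. The set $Y$ given by $(*)$ includes $\kappa_0$, so it is closed under all Skolem functions. Moreover, $\rho\subseteq Y$ and $|Y\cap\rho^{+(n+1)}|=\rho^{+n}$ for all $n<\omega$. Thus $\CC(\rho)$ holds.

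Since $\Ss$ does not change $V_\sigma$ and the remaining forcing is $\rho$-closed, $\rho$ stays regular and has no new bounded subsets.
\end{proof}

Let $\QQ(\rho,\mu,\sigma)$ be the forcing just used. Its cardinality is less than the least inaccessible cardinal above $\sigma$. It forces $2^{<\rho}=\rho$, because it collapses $\mu$ to $\rho$. Since $2^{\kappa_n}=\kappa_{n+1}$ holds in $W$ for all $n$, it also forces the GCH on the interval $[\rho,\sigma)$.

Recall that a forcing is of \emph{Prikry type} if it carries a suborder of \emph{direct} extensions such that every statement is decided by a direct extension of any given condition. Call an extension in $\QQ(\rho,\mu,\sigma)$ direct if it keeps the trunk of the first coordinate. This order is $\rho$-closed, and it makes $\QQ(\rho,\mu,\sigma)$ a forcing of Prikry type. Indeed, we first choose a name for a condition in the closed part that decides the given statement, and then shrink the tree to determine which way it is decided.

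We use Gitik's theorem that Easton support iterations of forcings of Prikry type, in the sense of \cite[Section 6.3]{Gi}, are of Prikry type. The same holds for their tails over the intermediate extensions. In such an iteration, an extension may be non-direct on only finitely many coordinates of the old support, and it is direct if it is direct on all of them.

\begin{proof}[Proof of Theorem \ref{thm:global}]
We define an iteration $\seq{\mathbb{I}_\alpha}{\alpha\leq\delta}$ of this kind, together with cardinals $\sigma_\alpha<\delta$. At stage $\alpha<\delta$, let $\lambda_\alpha=\sup(\{\omega\}\cup\Set{\sigma_\xi}{\xi<\alpha})$, and let $\mu_\alpha<\sigma_\alpha$ be the first two extendible cardinals above $\lambda_\alpha$ and $|\mathbb{I}_\alpha|$. They remain extendible after the small forcing $\mathbb{I}_\alpha$, and extendible cardinals are supercompact. In the extension by $\mathbb{I}_\alpha$, let $\rho_\alpha$ be the least regular cardinal that is at least $\lambda_\alpha$, and force with $\QQ(\rho_\alpha,\mu_\alpha,\sigma_\alpha)$.

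In that extension, the direct extension order of the tail starting at $\alpha$ is $\rho_\alpha$-closed. This holds because the same is true of each later iterand, and later direct limits are taken only at inaccessible cardinals above $\rho_\alpha$ and $|\mathbb{I}_\alpha|$. Hence this tail adds no bounded subsets of $\rho_\alpha$. As $\rho_{\alpha+1}$ is the successor of $\sigma_\alpha$, no subsets of $\sigma_\alpha$ are added after stage $\alpha$. So the final model satisfies, for every $\alpha<\delta$,
$$\sigma_\alpha=\rho_\alpha^{+\omega},\qquad\CC(\rho_\alpha),\qquad 2^{<\rho_\alpha}=\rho_\alpha,\qquad\text{and the GCH on }[\rho_\alpha,\sigma_\alpha).$$

Every infinite cardinal below $\delta$ in the final model is either of the form $\rho_\alpha^{+n}$, or a singular cardinal $\lambda_\alpha$ with successor $\rho_\alpha$. Therefore the GCH holds below $\delta$, and Lemma \ref{lem:up} gives $\CC(\kappa)$ for every regular $\kappa<\delta$. Finally, $\delta$ is Mahlo and $|\mathbb{I}_\alpha|<\delta$ for all $\alpha<\delta$, so $\mathbb{I}_\delta$ has the $\delta$-chain condition. Thus $\delta$ remains regular, and it is inaccessible in the final model.
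\end{proof}

\section{Open questions and concluding remarks}

The two large cardinals in Theorem \ref{thm:main} have different roles. The extendible cardinal supplies one embedding whose range contains a copy of every level of the construction. The supercompact cardinal moves these copies below $\sigma$, one at a time. We do not know whether the first role can be played by weaker cardinals.

\begin{question}
Is $\CC(\omega)$ consistent relative to infinitely many supercompact cardinals?
\end{question}

Our argument at $\rho$ begins and ends with $\rho$-closed collapses, and so Theorem \ref{thm:global} says nothing about $\CC(\kappa)$ for singular $\kappa$.

\begin{question}
Can $\CC(\kappa)$ hold for all infinite cardinals $\kappa$ simultaneously?
\end{question}

Finally, the sequential principles of \cite{BL} stop at length $\omega$, where they come close to Kunen's Inconsistency. Chang's Conjecture can be stated for longer sequences, and it is unclear whether it meets a similar barrier.

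\begin{question}
Is it consistent that every structure with domain $\aleph_{\omega+\omega}$ has an elementary substructure $X$ with $|X\cap\aleph_{\xi+1}|=\aleph_\xi$ for all $\xi<\omega+\omega$?
\end{question}

\end{document}
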